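\documentclass{amsart}
\usepackage{amssymb,booktabs,enumitem,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\bS}{\mathbf S}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

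\title[Obstructions to Disentangling Topological Superconductors]{Stable Homotopy Obstructions to Disentangling Topological Superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Topological superconductors are classified by real $K$-theory as long as their fermions do not interact. It has been open whether any of them, or any other invertible state without symmetry, remains nontrivial above dimension two once interactions and ancillas are allowed. We show that the generator remains nontrivial in every dimension in which there is one. For $d\equiv 0,1 \pmod 8$, the strong $\ZZ/2$ invariant depends only on the interacting phase. For $d=4j-2$, so does the strong integer invariant modulo the denominator of $B_{2j}/4j$. The obstructions come from permuting copies of the state. The plus-construction turns these permutations into the stable homotopy groups of spheres, where Adams's invariants detect them.
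\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Invertible Phases and Interactions}
In their work on invertible phases~\cite{JST26}, Jones, Sopenko and Thorngren observe that
\begin{quote}\centering
``there is a notable lack of non-trivial examples and invariants distinguishing different phases.''
\end{quote}
Candidates have long been available, namely the topological superconductors without symmetry (class D). The difficulty is that there are two ways to compare them.

\medskip
\noindent\textbf{Free Picture.} The ground state $\omega_J$ of a gapped, translation-invariant, quadratic Hamiltonian on $\ZZ^d$ is determined by a complex structure $J$ on the space of Majorana modes. Deformations through such Hamiltonians preserve the \emph{strong invariant}~\cite{Kit09}
\[
\nu(J)\in\pi_{2-d}KO=
\begin{cases}
\ZZ/2 & d\equiv 0,1 \pmod 8,\\
\ZZ & d\equiv 2,6\pmod 8,\\
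0&\text{otherwise.}
\end{cases}
\]

\noindent\textbf{Interacting Picture.} Two states lie in the same \emph{phase} if, after adding unentangled ancillas, some local Hamiltonian carries one to the other in finite time. This Hamiltonian need not be quadratic, weak or translation-invariant. A state is \emph{invertible} if its stack with some other state lies in the phase of a product state. The invertible phases form an abelian group $\CI_d$, and each $\omega_J$ defines an element of it.

\begin{question*}[Disentangling]
Is $\CI_d\neq 0$ for some $d>2$? In particular, can interactions disentangle a state with $\nu(J)\neq0$?
\end{question*}

The second question is a real one. In the presence of time-reversal symmetry, interactions do disentangle states with a nonzero free invariant~\cite{FK10}.

\subsection{Stable Homotopy Theory and Obstructions}
Ji and Yang~\cite{JY26} ask when a group action by quantum cellular automata (QCA) is conjugate to an on-site action. Their idea is to pass to a plus-construction, in which on-site actions of finite groups become null-homotopic, and to read off obstructions from the resulting infinite loop space.

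There is a similar picture for an action that every state comes with: the symmetric group $\Sigma_n$ permutes $n$ copies of it. If the state can be disentangled, then these actions are conjugate, compatibly in $n$, to on-site actions on a product state. The plus-construction of $B\Sigma_\infty$ is the base component of $\Omega^\infty\mathbb S$. So every stable cohomotopy class should give an obstruction to disentangling.

\medskip
\noindent\textbf{Obstruction Classes.} For a finite complex $Z$, write $\pi^{-d}(Z)$ for the stable cohomotopy group $[S^d\wedge Z_+,\Omega^\infty\mathbb S]$. Let $h\colon\pi^{-d}(Z)\to KO^{-d}(Z)$ be induced by the unit of $KO$. Throughout, $d\geq1$.

\begin{introthm}\label{thm:A}
Suppose that $\omega_J$ lies in the trivial interacting phase. Then, for every finite complex $Z$ of dimension at most two and every $\theta\in\pi^{-d}(Z)$,
\[
\nu(J)\cdot h(\theta)=0\in KO^{-2}(Z).
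\]
\end{introthm}

\noindent\textbf{Computations.} We evaluate these classes on a point and on Moore spaces. Let $m_j$ be the denominator of $B_{2j}/4j$, where $B_{2j}$ is the Bernoulli number. Thus $m_1,m_2,m_3,m_4=24,240,504,480$.

\begin{introthm}\label{thm:B}
Suppose that $\omega_J$ and $\omega_{J'}$ lie in the same interacting phase.
\begin{enumerate}[leftmargin=*]
\item If $d\equiv0,1\pmod 8$, then $\nu(J)=\nu(J')$.
\item If $d=4j-2$, then $\nu(J)\equiv\nu(J')\pmod{m_j}$.
\end{enumerate}
\end{introthm}

\begin{introcor}\label{cor:C}
For every $d\equiv0,1,2,6\pmod 8$, some finite-range, translation-invariant, gapped Hamiltonian on $\ZZ^d$ has an invertible ground state that is not in the trivial phase. Its class in $\CI_d$ has order two if $d\equiv 0,1\pmod 8$. If $d=4j-2$, its order is infinite or divisible by $m_j$.
\end{introcor}

The new cases are $d=6,8,9,10,14,\dots$. To our knowledge, they are the first invertible states without symmetry that are proved to be nontrivial above dimension two. Two things are not proved here. We do not show that the integer $\nu(J)$ itself is an invariant of the phase, as the field-theoretic classification predicts~\cite{FH21}. We also give no example made of spins alone.

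\medskip
In dimension one, the nontriviality of the Kitaev chain is known~\cite{BO21,Kub25}. In dimension two, Sopenko defined an index by permuting copies of a state around a twist defect, and later refined it; see~\cite{Sop25}. This is the closest precedent for our use of permutations. Nontrivial two-dimensional phases with infinite-dimensional sites are constructed in~\cite{JST26}. We claim no novelty for $d\le2$.

Kubota~\cite{Kub25} constructed Kitaev's spectrum of invertible states and determined its homotopy groups for $d\leq1$. He also describes a morphism to it from a shift of $KO$, given by second quantization. Theorem~\ref{thm:A} is what one expects from this morphism being linear over the sphere spectrum. Our proof is direct and does not use his construction. Other work treats weak interactions~\cite{MV26}, or relates permutations of copies to partition functions under a conjecture~\cite{DGP26}. The three-dimensional QCA recently proved to be nontrivial~\cite{Yan26,KLH26} are not known to produce nontrivial phases.

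Several devices in the proof are borrowed. Pulling a lattice system back along an immersion comes from Hastings's torus trick~\cite{Has13}. Creating a state together with its inverse in a region is Kitaev's pump; see~\cite{Kub25}. The sheets of Section~\ref{sec:homotopy} are a combinatorial version of Eliashberg's fold maps~\cite{Eli70}.

\section{Lattice Fermions and Their Phases}\label{sec:background}

\subsection{Evolutions and Phases}
We use the definition of phases from~\cite{KSY21}, with fermions allowed.

\begin{defn}
A \emph{lattice system} assigns a finite-dimensional $\ZZ/2$-graded Hilbert space $\CH_y$ to each $y\in\ZZ^d$. No uniform bound on the dimensions is assumed. Its observables form the graded tensor product of the algebras $\End(\CH_y)$. A \emph{product state} is given by a homogeneous unit vector at each site.
\end{defn}

Reversing the grading of $\CH_y$ does not change the observables. So when a product state has been singled out as the \emph{vacuum}, we take its vectors to be even.

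\begin{defn}
An \emph{interaction} is a family of even self-adjoint observables $\Phi_{y,r}(t)$, indexed by $y\in\ZZ^d$ and integers $r\geq0$, and piecewise continuous in $t\in[0,1]$. We require that $\Phi_{y,r}(t)$ is supported in the ball $B_r(y)$, and that for every $p$ there is a constant $C_p$ with
\[
\|\Phi_{y,r}(t)\|\leq C_p(1+r)^{-p}.
\]
The map on states generated by $\sum_{y,r}\Phi_{y,r}(t)$ in unit time is an \emph{evolution}. Two states lie in the same \emph{phase} if, after stacking each with a product state, they are related by an evolution and an on-site identification of the lattice systems. The \emph{trivial phase} is the phase of the product states.
\end{defn}

Composites and inverses of evolutions are evolutions. The only many-body estimate that we need is the following standard one.

\begin{lemma}\label{lem:local}
Consider two lattice systems, each with a product state and an interaction, and with the same constants $C_p$. Suppose that the sites and the initial vectors agree in $B_{3R}(y)$. Suppose also that the terms $\Phi_{y',r}$ agree for $y'\in B_{2R}(y)$ and $r\leq\sqrt R$. Then the restrictions of the evolved states to $B_R(y)$ differ in norm by $O(R^{-\infty})$. The bound depends only on $d$ and the $C_p$.
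\end{lemma}

\begin{proof}
Let $\Phi'$ consist of the common terms. It acts inside $B_{3R}(y)$, so it suffices to compare either interaction $\Phi$ with $\Phi'$. Let $a$ be supported in $B_R(y)$, with $\|a\|\le1$. By Duhamel's formula, the two evolutions of $a$ differ by at most the time integral of $\sum\|[\Phi_{y',r}(t),a_t]\|$. Here $a_t$ is $a$ evolved by $\Phi'$ over a subinterval, and the sum runs over the terms of $\Phi$ that are not in $\Phi'$.

The terms with $y'\in B_{2R}(y)$ and $r>\sqrt R$ have total norm $O(R^{-\infty})$. So do those with $y'\notin B_{2R}(y)$ and $r>|y'-y|/4$. Each remaining term is supported at distance at least $|y'-y|/4$ from $B_R(y)$. The Lieb--Robinson bound for even interactions~\cite{NSY18} bounds its commutator with $a_t$ by $\|\Phi_{y',r}(t)\|\,O(|y'-y|^{-\infty})$, independently of the on-site dimensions. These bounds sum to $O(R^{-\infty})$.
\end{proof}

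\subsection{Quasi-Free States}
Let $W$ be a real Hilbert space, with Majorana operators $c_i$ attached to an orthonormal basis. The \emph{covariance} of a state $\omega$ is the real skew contraction $C_{ii'}=\frac{\sqrt{-1}}2\,\omega([c_i,c_{i'}])$. Each orthogonal complex structure $J$ on $W$ is the covariance of exactly one state, the pure quasi-free state $\omega_J$.

Suppose that $W$ is finite-dimensional, with a reference complex structure $J_0$. The Fock space $\CF(W)$ is the complex exterior algebra of $(W,J_0)$, with signs chosen so that its vacuum vector represents $\omega_{J_0}$. Every other $\omega_J$ is represented by a homogeneous line $\lambda(J)\subset\CF(W)$. A continuous family $(J_z)_{z\in Z}$ has a class $[J_z]-[J_0]$ in $KO^{-2}(Z)=[Z,O/U]$.

\begin{lemma}\label{lem:line}
Let $Z$ be a finite complex of dimension at most two. Suppose that there is a continuous family of even vectors $\psi_z\in\CF(W)$ such that $\psi_z$ is never orthogonal to $\lambda(J_z)$. Then $[J_z]-[J_0]=0$.
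\end{lemma}

\begin{proof}
Projecting $\psi_z$ to $\lambda(J_z)$ shows that these lines are even and form a trivial line bundle. The two components of $O/U$ are distinguished by the parity of $\lambda$. The even component is simply connected. Its second homotopy group is $\ZZ$, generated by $SO(4)/U(2)$. The map $\lambda$ identifies this sphere with the projective line of $\CF(\RR^4)^{\mathrm{even}}$, so $c_1(\lambda)$ is an isomorphism on $\pi_2$. Hence $c_1(\lambda)$ classifies maps from a $2$-complex to the even component.
\end{proof}

From now on, $V$ is a finite-dimensional real inner product space with a complex structure $J_0$, and $J$ is a translation-invariant complex structure on $\ell^2(\ZZ^d;V)$ with rapidly decaying matrix entries. Equivalently, $J$ is a smooth function on the torus $T^d$ with
\[
J(k)^*=-J(k),\qquad J(k)^2=-1,\qquad \overline{J(k)}=J(-k).
\]
Give $T^d$ the involution $k\mapsto-k$. Stable homotopy classes of such functions describe the Real $K$-group $KR^{-2}(T^d)$~\cite{Ati66,BL16}, and we put $u=[J]-[J_0]$.

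The $KO^*(\pt)$-module $KR^*(T^1)$ is free on $1$ and a class $b$ of degree $-1$. So $KR^*(T^d)$ is free on the products $b_S=\prod_{i\in S}b_i$, for $S\subset\{1,\dots,d\}$.

\begin{defn}
The \emph{strong invariant} $\nu(J)\in KO^{d-2}(\pt)=\pi_{2-d}KO$ is the coefficient of $b_1\cdots b_d$ in $u$.
\end{defn}

The inverse of $\omega_J$ is $\omega_{-J}$, and we need an explicit reason for this. On two layers, put
\[
D_J=\begin{pmatrix}J&0\\0&-J\end{pmatrix},\qquad
K=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
a_J=\tfrac\pi4KD_J .
\]
The complex structures $D_J$ and $K$ anticommute. Hence $a_J$ is skew and $e^{a_J}D_Je^{-a_J}=-K$. The path
\begin{equation}\label{eq:g}
g_s=e^{-sa_J}e^{sa_{J_0}},\qquad 0\le s\le1,
\end{equation}
therefore satisfies $g_0=1$ and $g_1D_{J_0}g_1^{-1}=D_J$. It follows that $[-J]-[-J_0]=-u$.

Let $\Gamma$ be the quadratic interaction that generates first $e^{a_{J_0}}$ and then $e^{-a_J}$. We assign each term $c_ic_{i'}$ to the site of its first index. The evolution of $\Gamma$ takes the product state $\omega_{J_0}\otimes\omega_{-J_0}$ to $\omega_J\otimes\omega_{-J}$. Thus $\omega_J$ is invertible.

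\begin{remark}\label{rmk:product}
Suppose that $\omega_J$ is trivial. Then for some product state $\kappa$, the state $\omega_J\otimes\kappa$ is the evolution of a product state. We may take the latter to be $\omega_{J_0}\otimes\kappa$.

Indeed, the set of sites at which the two product vectors have different parity is the mod $2$ boundary of a possibly infinite set of edges parallel to the first axis. On each such edge, apply the product of one Majorana operator from each end. These even gates form two layers, and they correct the parities. An on-site evolution does the rest.
\end{remark}

\subsection{Quantization}
Consider a matrix-valued symbol $p(x,k)$ on $\RR^d\times T^d$ that is continuous and compactly supported in $x$, and uniformly smooth in $k$. Write $\hat p(x,n)$ for its Fourier coefficients. Define an operator on $\ell^2(\ZZ^d)$ by
\[
\Op_L(p)_{y,y'}=\hat p(y/L,\,y-y').
\]
As $L\to\infty$, this assignment preserves products and adjoints up to errors that tend to zero in norm. It also preserves the real structure. So it is an asymptotic morphism in the sense of~\cite{CH90}, and it induces a $KO^*(Z)$-linear map
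\[
q\colon KR^*_c(\RR^d\times T^d\times Z)\longrightarrow KO^*(Z).
\]

In degree $-2$, this map is explicit. Let $\CJ_z(x,k)$ be a family of Real complex structures that equals a constant $\CJ_0$ for large $x$. For large $L$, any continuous family of complex structures that is uniformly close to $\CJ_0+\Op_L(\CJ_z-\CJ_0)$, and differs from $\CJ_0$ on only finitely many sites, represents $q([\CJ]-[\CJ_0])$ relative to $\CJ_0$.

The next statement is a form of the lattice index theorem; compare~\cite{Yam20,Kub20}.

\begin{prop}\label{prop:index}
For $\xi\in KO^0_c(\RR^d\times Z)=KO^{-d}(Z)$, we have
\[
q(\xi\boxtimes u)=\pm\,\nu(J)\,\xi.
\]
\end{prop}

\begin{proof}
Let $\tau$ be the generator of $KO_c^1(\RR)$. Then $\xi$ is the product of $\tau_1\cdots\tau_d$ with a class on $Z$. By linearity, it suffices to compute $q(\tau_1\cdots\tau_d\boxtimes b_S)$ when $Z$ is a point.

Our asymptotic morphism is the $d$-th tensor power of the one for $d=1$. So this class is, up to sign, a product of factors $q(\tau\boxtimes1)$ and $q(\tau\boxtimes b)$. The first lies in $KO^1(\pt)=0$. The second lies in $KO^0(\pt)=\ZZ$ and may be computed after complexification. After wrapping a large interval around a circle, it becomes the Bott invariant of the clock and shift matrices, which is $\pm1$~\cite{EL91}. Thus only $b_1\cdots b_d$ contributes, and it contributes $\pm1$.
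\end{proof}

\section{Homotopical Interpretation of Disentangling}\label{sec:homotopy}

In this section we prove Theorem~\ref{thm:A}. We first turn a stable cohomotopy class into a pattern of copies of $\omega_J$ and $\omega_{-J}$ spread over $\RR^d$.

\subsection{Sheets and Their Symbols}
Let $\bS$ be the category of pairs $(A_+,A_-)$ of finite sets. A morphism consists of injections $A_\pm\to A'_\pm$, together with a bijection between the complements of their images. This is Quillen's group completion $S^{-1}S$ of the groupoid of finite sets. Let $B_0$ be the component of $B\bS$ that contains the base point $(\emptyset,\emptyset)$.

\begin{theorem}[Barratt--Priddy--Quillen; see \cite{BP72,Seg74,Gra76}]\label{thm:BPQ}
There is an equivalence $B\bS\simeq\Omega^\infty\mathbb S$. The functors $A\mapsto(A,\{1,\dots,n\})$ on sets of size $n$ induce a homology equivalence $B\Sigma_\infty\to B_0$, which identifies $B_0$ with $B\Sigma_\infty^+$. The class $h\in KO^0(B_0)$ given by the unit of $KO$ restricts on $B\Sigma_n$ to $\rho_n-n$, where $\rho_n$ is the permutation bundle.
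\end{theorem}

\begin{construction}[Sheets]\label{con:sheets}
A point of $B\bS$ is represented by a chain $A^0\to\dots\to A^p$ with barycentric coordinates $t_0,\dots,t_p>0$. Its \emph{positive} and \emph{negative sheets} are the elements of $A^p_+$ and $A^p_-$. The \emph{weight} $w$ of a sheet is the sum of the $t_i$ over those $i$ for which the sheet comes from $A^i$.

The sheets of weight less than $1$ are those that do not come from $A^0$. The morphism $A^0\to A^p$ matches them in \emph{pairs} of opposite sign and equal weight.

This recipe is compatible with faces and degeneracies. As a coordinate tends to zero, only two things can happen: pairs whose weight tends to $0$ disappear, and pairs whose weight tends to $1$ lose their matching. Consequently, for each $\delta>0$, every point of a finite subcomplex has a neighborhood with the following properties.
\begin{itemize}[leftmargin=*]
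\item The sheets at the point extend to disjoint continuous sections, whose weights stay within $\delta$ of their values at the point.
\item All other sheets have weight less than $\delta$.
\item The matching is continuous wherever $w<1$.
\end{itemize}
\end{construction}

Fix a continuous function $\chi\colon[0,1]\to[0,1]$ with $\chi(w)=0$ for $w\leq0.2$ and $\chi(w)=1$ for $w\geq0.3$.

\begin{construction}[The symbol]\label{con:symbol}
Let $X$ be a finite complex, and pull the sheets back along a map $f\colon X\to B\bS$. We first choose a \emph{frame}. This is a continuous assignment of a vector $v(a)\in\RR^N\oplus\RR^N$ to each sheet $a$ of weight greater than $0.05$. Positive sheets go to the first summand and negative sheets to the second, and the vectors over each point are orthonormal.

To construct one, cover $X$ by finitely many neighborhoods as in Construction~\ref{con:sheets}, with $\delta=0.025$. Choose subordinate functions $\phi_i$ with $\sum\phi_i^2=1$. Give each section $s$ over the $i$-th neighborhood its own basis vector $e_{i,s}$. Now put $v(a)=\sum_i\phi_i\,e_{i,s_i(a)}$, where $s_i(a)$ is the section that contains $a$. Any two frames are homotopic after enlarging $N$.

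Let $\CJ_0$ be the constant complex structure $(1\otimes J_0)\oplus(1\otimes -J_0)$ on $(\RR^N\oplus\RR^N)\otimes V$. Define $\CJ_f$ on $X\times T^d$ as follows.
\begin{itemize}[leftmargin=*]
\item On $v(a)\otimes V$, for a sheet $a$ of weight $1$, it is $\pm J(k)$ according to the sign of $a$.
\item On the two copies of $V$ belonging to a pair of weight $w$, it is $g_{\chi(w)}D_{J_0}g_{\chi(w)}^{-1}$, with $g_s=g_s(k)$ as in~\eqref{eq:g}.
\item On the orthogonal complement, it is $\CJ_0$.
\end{itemize}
The second formula gives $D_{J_0}$ for $w\le0.2$ and $D_J$ for $w\geq0.3$. Hence $\CJ_f$ is a continuous Real complex structure.
\end{construction}

\subsection{Vanishing of the Obstruction}
Represent $\theta\in\pi^{-d}(Z)$ by a map $f\colon S^d\times Z\to B_0$ that equals the base point near $\{\infty\}\times Z$. Write $\CJ_z(x,k)$ for the resulting symbol on $\RR^d\times T^d\times Z$. It equals $\CJ_0$ for large $x$.

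Let $\Lambda_L\subset\ZZ^d$ be a cube of side $O(L)$ containing every $y$ for which some $f(y/L,z)$ has a sheet. Put
\[
W_L=\ell^2(\Lambda_L)\otimes(\RR^N\oplus\RR^N)\otimes V,
\]
with reference complex structure $\CJ_0$. We extend covariances on $W_L$ by $\CJ_0$ outside $\Lambda_L$.

Theorem~\ref{thm:A} rests on two lemmas, which are proved in the next two subsections. The first concerns free fermions only. The second is where the hypothesis enters.

\begin{lemma}\label{lem:symbol}
In $KR_c^{-2}(\RR^d\times T^d\times Z)$, we have $[\CJ]-[\CJ_0]=h(\theta)\boxtimes u$.
\end{lemma}

\begin{lemma}\label{lem:vector}
Suppose that $\omega_J$ is trivial. For all large $L$, there is a continuous family of even unit vectors $\psi_z\in\CF(W_L)$ whose covariances $C_z$ satisfy
\[
\Tr(1+C_z^2)\to0,\qquad \|C_z-\CJ_0-\Op_L(\CJ_z-\CJ_0)\|\to0
\]
as $L\to\infty$, uniformly in $z$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
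Since $C_z$ is a skew contraction, $1+C_z^2=1-|C_z|^2$ is nonnegative. By the first estimate of Lemma~\ref{lem:vector}, $C_z$ is invertible for large $L$. Moreover, the complex structure $J_z=C_z|C_z|^{-1}$ is continuous in $z$, and $\|J_z-C_z\|\to0$.

The number operator of $J_z$ has kernel $\lambda(J_z)$, and its other eigenvalues are at least $1$. Its expectation in $\psi_z$ is
\[
\tfrac14\Tr(1-|C_z|)\leq\tfrac14\Tr(1+C_z^2)<1.
\]
So $\psi_z$ is not orthogonal to $\lambda(J_z)$. Lemma~\ref{lem:line} gives $[J_z]-[\CJ_0]=0$.

By the second estimate, this class equals $q([\CJ]-[\CJ_0])$. By Lemma~\ref{lem:symbol} and Proposition~\ref{prop:index}, the latter is $\pm\nu(J)h(\theta)$.
\end{proof}

\subsection{The Symbol and the Plus-Construction}

\begin{proof}[Proof of Lemma~\ref{lem:symbol}]
For each finite subcomplex $X\subset B_0$, Construction~\ref{con:symbol} gives a class
\[
\Delta_X=[\CJ]-[\CJ_0]-h\boxtimes u\in KR^{-2}(X\times T^d).
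\]
These classes do not depend on the frame, and they are compatible with restriction. As a functor of $X$, the group on the right is a sum of shifts of $KO$-cohomology, so stable maps act on it.

On a finite subcomplex of $B\Sigma_n$, every sheet has weight $1$. The positive sheets span $\rho_n$, and the negative sheets span a trivial bundle of rank $n$. There we get
\[
[\CJ]-[\CJ_0]=\rho_n\boxtimes u+n\,([-J]-[-J_0])=(\rho_n-n)\boxtimes u.
\]
Thus $\Delta$ vanishes on every finite subcomplex of every $B\Sigma_n$.

The homology equivalence $B\Sigma_\infty\to B_0$ is an equivalence of suspension spectra. So the inclusion of a finite subcomplex $X\subset B_0$ factors stably through a finite subcomplex of some $B\Sigma_n$. The stable homotopy that gives this factorization lies in a finite subcomplex of $B_0$. Therefore $\Delta_X=0$ for every $X$.

Pulling back along $f$ proves the formula on $S^d\times T^d\times Z$. The compactly supported group injects into the group of this space, because $\{\infty\}\times Z$ is a retract of $S^d\times Z$.
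\end{proof}

\subsection{Preparing the State on the Sheets}
The idea is to run a disentangling evolution backwards on every sheet. Near a fold, where a pair of sheets ends, the contributions of the two sheets are arranged to cancel. The interactions then leave no trace in the final state.

\begin{proof}[Proof of Lemma~\ref{lem:vector}]
By Remark~\ref{rmk:product}, there are ancillas with vacuum $\kappa$, and an interaction $\Phi$ whose evolution takes $\Omega=\omega_{J_0}\otimes\kappa$ to $\omega_J\otimes\kappa$.

\medskip
\noindent\textbf{Step 1: An identity on $\ZZ^d$.} Consider three layers.
\begin{itemize}[leftmargin=*]
\item The \emph{plus} layer ($+$) and the \emph{spare} layer ($0$) are copies of the system on which $\Phi$ acts, ancillas included. Each has vacuum $\Omega$.
\item The \emph{minus} layer ($-$) has modes $V$ and vacuum $\omega_{-J_0}$.
\end{itemize}
In this step, $\chi$ and $\sigma$ denote arbitrary functions $\ZZ^d\to[0,1]$. Let $U_\chi$ and $G_\chi$ be the evolutions generated by $\chi(y)\Phi_{y,r}$ and $\chi(y)\Gamma_{y,r}$. Superscripts indicate the layers on which they act. The evolution $G_\chi$ leaves the ancillas alone, and conjugates covariances by
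\begin{equation}\label{eq:gchi}
g_\chi=\exp\bigl(-\tfrac12(\chi a_J+a_J\chi)\bigr)\exp(\chi a_{J_0}).
\end{equation}

Let $F_y$ be the graded flip of the plus and spare layers at $y$. Let $E_\sigma$ be the on-site evolution with gates $\exp(\sqrt{-1}\,\pi\sigma(y)(1-F_y)/2)$. It fixes $\Omega\otimes\Omega$ for every $\sigma$, and $E_1$ exchanges the two layers. Put
\begin{equation}\label{eq:T}
T_{\chi,\sigma}=U_\chi^{+}\,E_\sigma\,(U_\chi^{0})^{-1}\,G_\chi^{0-}.
\end{equation}
We claim that
\begin{equation}\label{eq:key}
T_{\chi,\sigma}(\mathrm{vacuum})=G_\chi^{+-}(\mathrm{vacuum})\qquad\text{if }\sigma\equiv1\text{ or }\chi\equiv1.
\end{equation}

If $\sigma\equiv1$, move $E_1$ to the right in~\eqref{eq:T}. This gives $T_{\chi,1}=G_\chi^{+-}E_1$, and $E_1$ fixes the vacuum.

If $\chi\equiv1$, then $G_1^{0-}$ produces $\omega_J\otimes\kappa$ on the spare layer and $\omega_{-J}$ on the minus layer. Next, $(U_1^0)^{-1}$ returns the spare layer to $\Omega$. So $E_\sigma$ has no effect. Finally, $U_1^+$ produces $\omega_J\otimes\kappa$ on the plus layer. This proves~\eqref{eq:key}.

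\medskip
\noindent\textbf{Step 2: Transfer to the sheets.} We return to the function $\chi(w)$ fixed earlier. Fix also a continuous $\sigma\colon[0,1]\to[0,1]$ with $\sigma(w)=1$ for $w\le0.5$ and $\sigma(w)=0$ for $w\geq0.6$.

By Construction~\ref{con:sheets} and compactness, there is $\varepsilon\in(0,1)$ such that the following holds over every ball $B_\varepsilon(x)\times\{z\}$.
\begin{itemize}
\item[$(*)$] The sheets of weight at least $0.1$ at the center extend uniquely to disjoint continuous sections. Their weights differ from the central values by less than $0.05$. All other sheets have weight less than $0.15$.
\end{itemize}

For each $z$ and $L$, we build a finite lattice system. At the site $y$, place the site $y$ of a plus layer for each positive sheet of $f(y/L,z)$. For each negative sheet, place the site $y$ of a minus layer and of a spare layer. Start from the vacuum, and perform the four evolutions of~\eqref{eq:T} in order, as follows.
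\begin{itemize}[leftmargin=*]
\item For $G^{0-}$ and $(U^0)^{-1}$, use the negative sheets. For $U^+$, use the positive sheets. For each site $y$ and each such sheet over it, of weight $w$, take the terms centered at $y$ with $r\leq\sqrt L$. Multiply them by $\chi(w)$, and let them act along the section through that sheet.
\item For $E$, apply to each pair of weight $w$ the gate with parameter $\sigma(w)$. It acts between the plus layer of the positive sheet and the spare layer of its partner.
\end{itemize}
For large $L$, the required sections exist by $(*)$, since $\chi(w)\neq0$ implies $w>0.2$. Call the resulting unit vector $\Psi_z$. It is even, because it is obtained from the vacuum by even unitaries.

By $(*)$, the factors of weight less than $0.15$ are touched only by $E$, which acts on two vacua. So they remain exactly in the vacuum, and we may add or discard them at will. Near any $z_0$, we can therefore use one finite set of tensor factors, on which the Hamiltonians depend continuously on $z$. In this sense $\Psi_z$ is continuous in $z$.

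The number of sheets over a point is bounded. Hence the four stages together form an interaction on $\ZZ^d$ whose constants $C_p$ do not depend on $L$ or $z$.

\medskip
\noindent\textbf{Step 3: The local form of $\Psi_z$.} Fix a site $y_0$, and put $R=\varepsilon L/3$. Over $B_{3R}(y_0)$, the sections of $(*)$ fall into blocks according to their weight $w_0$ at the center.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $w_0\leq0.4$, the section belongs to a pair, and $\sigma=1$ on the whole ball.
\item If $0.4<w_0<0.7$, the section belongs to a pair, and $\chi=1$ on the whole ball.
\item If $w_0\geq0.7$, then $\chi=1$ and $\sigma=0$ on the whole ball. The section is a block by itself.
\end{enumerate}
No term centered in $B_{2R}(y_0)$ couples two different blocks.

Replace each block by complete layers on $\ZZ^d$. Extend its functions $\chi$ and $\sigma$ beyond the ball, keeping constant those that are constant on it. By Lemma~\ref{lem:local}, the state of $\Psi_z$ on $B_R(y_0)$ is within $O(L^{-\infty})$ of the state obtained by running~\eqref{eq:T} on these complete layers.

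That state is computed by~\eqref{eq:key}. In case~(iii), we use the part of the computation that concerns the layers present. The ancillas and spare layers end in the vacuum. The remaining modes end in a pure quasi-free state, whose covariance $I$ is the direct sum of
\[
g_\chi D_{J_0}g_\chi^{-1}\ \text{ for each pair in (i) or (ii)},\qquad \pm J\ \text{ for each section in (iii)}.
\]

We record three properties of $I$. All bounds are uniform in $y_0$ and $z$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The operator $I$ is orthogonal.
\item For every $p$, the entries $I_{y,y'}$ are $O((1+|y-y'|)^{-p})$, uniformly in $L$. Indeed, the matrices with $\sum_n(1+|n|)^p\sup_y\|M_{y,y+n}\|<\infty$ form a Banach algebra. The exponents in~\eqref{eq:gchi} are bounded in it.
\item For fixed $n$, the difference between $I_{y_0,y_0+n}$ and the same entry with $\chi$ replaced by the constant $\chi(w_0)$ tends to zero as $L\to\infty$. To see this, expand~\eqref{eq:gchi} in a power series. Then use uniform continuity of the weights and dominated convergence.
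\end{enumerate}

\medskip
\noindent\textbf{Step 4: The covariance.} At each of the $O(L^d)$ sites, the ancillas and spare layers are in their vacuum with probability $1-O(L^{-\infty})$, by Step~3. Contract all of them with their vacuum vectors. The resulting vector is even and has norm $1-O(L^{-\infty})$. We normalize it.

The frame $v$ embeds the remaining modes isometrically in $W_L$, once the sheets of weight at most $0.05$ are discarded. This embedding is complex-linear for the vacuum complex structures. It therefore induces an isometry of exterior algebras that preserves the vacuum. Let $\psi_z\in\CF(W_L)$ be the image of our vector. It is even and continuous in $z$.

For $|y-y_0|\leq R$, the entry $(C_z)_{y_0,y}$ is within $O(L^{-\infty})$ of the corresponding entry of $I$. Here $I$ is written in the frame $v$ and extended by $\CJ_0$ on the complement of the frame.

By (a) and (b), in each row of $C_z$ at $y_0$, the squares of the entries within distance $R$ sum to at least $1-O(L^{-\infty})$. Since $C_z$ is a contraction, the squares of all entries in that row sum to at most $1$. This has two consequences. Summing over the $O(L^d)$ rows gives
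\[
\Tr(1+C_z^2)=O(L^{-\infty}).
\]
In addition, all entries of $C_z$ at distance greater than $R$ are $O(L^{-\infty})$.

It remains to bound $M=C_z-\CJ_0-\Op_L(\CJ_z-\CJ_0)$. We do so by the Schur test. Fix $n_0$.
\begin{itemize}[leftmargin=*]
\item The entries of $M$ at distance at most $n_0$ tend to zero uniformly. This follows from (c), the uniform continuity of the frame, and the definition of $\CJ$.
\item The entries at distance between $n_0$ and $R$ contribute $O(n_0^{-1})+O(L^{-\infty})$ to each row and column sum. This follows from (b) and the smoothness of $\CJ$ in $k$.
\item The entries at distance greater than $R$ contribute $O(L^{-\infty})$. Here we use that $C_z-\CJ_0$ is supported in $\Lambda_L\times\Lambda_L$.
\end{itemize}
Letting first $L$ and then $n_0$ tend to infinity gives $\|M\|\to0$.
\end{proof}

\section{$KO$-Theory Computations}\label{sec:computation}

We now deduce Theorem~\ref{thm:B} and Corollary~\ref{cor:C}. Recall that
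\[
\pi_*KO=\ZZ[\eta,\alpha,\beta^{\pm1}]/(2\eta,\ \eta^3,\ \eta\alpha,\ \alpha^2-4\beta),
\]
with $\eta$, $\alpha$ and $\beta$ in degrees $1$, $4$ and $8$.

We also recall the real $e$-invariant of a class $\gamma\in\pi_{4j-1}\mathbb S$. Since $\pi_{4j-1}KO=0$, the unit $\mathbb S\to KO$ extends to a map $\zeta$ on the cofiber $C_\gamma=\mathbb S\cup_\gamma e^{4j}$. Rationally, $C_\gamma$ splits canonically into two spheres. The restriction of $\zeta$ to the top sphere gives
\[
e_\RR(\gamma)\in(\pi_{4j}KO\otimes\QQ)/\pi_{4j}KO\cong\QQ/\ZZ.
\]

\begin{theorem}[Adams {\cite[Theorems 1.2, 1.5 and 1.6]{Ada66}}]\label{thm:Adams}
\leavevmode
\begin{enumerate}[leftmargin=*]
\item For every $k\geq0$, there is $\mu_{8k+1}\in\pi_{8k+1}\mathbb S$ of order two with $h(\mu_{8k+1})=\eta\beta^k$.
\item For every $j\geq1$, there is $\gamma\in\pi_{4j-1}\mathbb S$ with $e_\RR(\gamma)=1/m_j$.
\end{enumerate}
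\end{theorem}

Write $M_r=S^1\cup_re^2$ for the Moore space. Any element of $\pi_{d+1}\mathbb S$ that is killed by $r$ extends to a reduced class in $\pi^{-d}(M_r)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Stack both states with $\omega_{-J'}$. Then $\omega_{J\oplus-J'}$ is trivial, and its strong invariant is $\nu(J)-\nu(J')$. So we may assume that $\omega_J$ is trivial. We must show that $\nu=\nu(J)$ vanishes in case~(1), and that it is divisible by $m_j$ in case~(2).

\medskip
\noindent\textbf{The case $d=8k+1$.} Suppose that $\nu\neq0$, so that $\nu=\eta\beta^{-k}$. Take $Z=\pt$ and $\theta=\mu_{8k+1}$. Then $\nu\,h(\theta)=\eta^2\neq0$, which contradicts Theorem~\ref{thm:A}.

\medskip
\noindent\textbf{The case $d=8k$.} Suppose that $\nu\neq0$, so that $\nu=\eta^2\beta^{-k}$. Take $Z=M_2$, and let $\theta$ extend $\mu_{8k+1}$. The class $\xi=\beta^{-k}h(\theta)\in\widetilde{KO}{}^0(M_2)$ restricts to $\eta$ on $S^1$. So $\eta\xi$ restricts to $\eta^2$, and is therefore nonzero. The Bott sequence
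\[
\widetilde K^{-3}(M_2)\longrightarrow\widetilde{KO}{}^{-1}(M_2)\xrightarrow{\ \eta\ }\widetilde{KO}{}^{-2}(M_2)
\]
is exact. Its first term is zero, because the reduced integral cohomology of $M_2$ is concentrated in degree two. Hence $\nu\,h(\theta)=\eta^2\xi\neq0$. This again contradicts Theorem~\ref{thm:A}.

\medskip
\noindent\textbf{The case $d=4j-2$.} Take $\gamma$ as in Theorem~\ref{thm:Adams}(2), and let $r$ be its order. Then $m_j$ divides $r$. Take $Z=M_r$, and let $\theta$ extend $\gamma$. Since $\pi_{d+1}KO=\pi_3KO=0$, the top cell of $M_r$ gives identifications
\[
\widetilde{KO}{}^{-d}(M_r)=\pi_{d+2}KO/r\cong\ZZ/r,\qquad \widetilde{KO}{}^{-2}(M_r)=\pi_4KO/r\cong\ZZ/r.
\]

The stable map $\theta\colon\Sigma^dM_r\to\mathbb S$ restricts to $\gamma$ on the bottom cell. So it induces a map of cofibers $S^{4j}\to C_\gamma$, which has degree $\pm r$ on the top cell. Composing this map with $\zeta$ gives
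\[
h(\theta)=\pm\,r\,e_\RR(\gamma)=\pm\,r/m_j\in\ZZ/r.
\]

Both $2-d$ and $d+2$ are multiples of four, and their sum is four. Thus one of them is a multiple of eight. It follows that the product $\pi_{2-d}KO\otimes\pi_{d+2}KO\to\pi_4KO$ is an isomorphism. Therefore
\[
\nu\,h(\theta)=\pm\,\nu r/m_j\in\ZZ/r.
\]
By Theorem~\ref{thm:A} this class vanishes, so $m_j$ divides $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $\nu$ be a generator of $\pi_{2-d}KO$. Represent $\nu\,b_1\cdots b_d\in KR^{-2}(T^d)$ by a Real complex structure, relative to a constant one. Approximate it uniformly by an invertible, skew-adjoint, Real trigonometric polynomial $H(k)$.

This polynomial defines a gapped quadratic Hamiltonian of finite range. With the appropriate overall sign, its ground state is $\omega_J$ for $J=H|H|^{-1}$. The symbol $J$ is smooth, and $\nu(J)=\nu$. The state $\omega_J$ is invertible by~\eqref{eq:g}.

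The stack of $n$ copies of $\omega_J$ has strong invariant $n\nu$. So Theorem~\ref{thm:B} gives the stated lower bounds on the order.

Finally, suppose that $d\equiv0,1\pmod 8$. Then $2\nu\,b_1\cdots b_d=0$, so $J\oplus J$ is stably homotopic to a constant. Choose a smooth homotopy $J_t$. It is generated by the quadratic interaction with one-particle generator $\frac12J_t\dot J_t$. Hence the order is exactly two.
\end{proof}

\begin{remark}
For $d=8k+1$, the obstruction is the fermion parity of the ground state on the sheets of $\mu_{8k+1}$. For $d=1$, it is the familiar odd parity of the periodic Kitaev chain. For $d=9$, it may be viewed as a lattice counterpart of Hitchin's mod $2$ index on an exotic sphere~\cite{Hit74}. The proofs above do not use this interpretation.
\end{remark}

\end{document}
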